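\documentclass[oneside,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,enumerate}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Can}{{}^\omega 2}
\newcommand{\seqo}{{}^{<\omega}\omega}
\newcommand{\leng}{{\rm lh}}
\newcommand{\conc}{{}^\smallfrown}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\ADL}{\mathsf{AD^L}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\DCR}{\mathsf{DC}(\mathbb{R})}
\newcommand{\ACOR}{\mathsf{AC}_\omega(\mathbb{R})}
\newcommand{\SLO}{\mathsf{SLO}}
\newcommand{\SLOL}{\mathsf{SLO^L}}
\newcommand{\SLOW}{\mathsf{SLO^W}}
\newcommand{\NFS}{\lnot\mathsf{FS}}
\newcommand{\pI}{\mathbf{I}}
\newcommand{\pII}{\mathbf{II}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Bor}{\mathsf{Bor}}
\newcommand{\bSigma}{\mathbf{\Sigma}}
\newcommand{\bPi}{\mathbf{\Pi}}
\newcommand{\bDelta}{\mathbf{\Delta}}
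\newcommand{\bN}{\mathbf{N}}
\newcommand{\fhi}{\varphi}
\newcommand{\imp}{\Rightarrow}
\newcommand{\restr}[2]{#1 \restriction #2}
\newcommand{\seq}[2]{\langle #1 \mid #2 \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The strength of semi-linear ordering for sets of reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if Wadge's Lemma holds for some set of functions indexed by the
reals, then every Suslin set is determined. Under $\DCR$ it follows that the
Axiom of Determinacy holds in $L(\RR)$, as conjectured by Solovay. We also show
that Wadge's Lemma for Borel reductions implies Lipschitz determinacy and the
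nonexistence of flip-sets. Hence, under $\DCR$, the hierarchy induced by a
Borel-amenable set of reductions looks like the Wadge hierarchy as soon as it is
semi-linearly ordered.
\end{abstract}

\maketitle

\section{Introduction}

A basic way of comparing two subsets $A,B$ of the Baire space
$\RR={}^\omega\omega$ is to ask whether $A$ is the preimage of $B$ under a
function from a prescribed set $\F$. When this happens we write $A\leq_\F B$.
W.~Wadge \cite{wadge} deduced from the Axiom of Determinacy $\AD$ the
\emph{Semi-Linear Ordering Principle}
\begin{equation}\tag{$\SLO^\F$}
\forall A,B\subseteq\RR\;({A\leq_\F B}\ \vee\ {\RR\setminus B\leq_\F A})
\end{equation}
for the set $\W$ of continuous functions, and even for the set $\LL$ of
Lipschitz functions with constant $1$. The larger $\F$ is, the less the
principle asks for.

Under $\AD+\DCR$ the structure of the $\W$-degrees is completely known.
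A.~Andretta and D.~A.~Martin \cite{am} found the same structure for the set
$\Bor$ of Borel functions, and L.~Motto Ros \cite{mr} found it for every
\emph{Borel-amenable} set of reductions $\F$. His theorem is proved from
$\SLOL+\NFS+\DCR$, where $\NFS$ says that there are no flip-sets. Its
conclusion, however, only evidently requires $\SLO^\F$. This leads to two
questions.

\begin{question}\label{q1}
Let $\F$ be Borel-amenable and assume $\DCR$. Does $\SLO^\F$ suffice to
determine the structure of the $\F$-degrees?
\end{question}

\begin{question}\label{q2}
How much determinacy can be recovered from $\SLO^\F$?
\end{question}

Concerning the first, Andretta \cite{a03,a06} proved that $\SLOW$, $\SLOL$, the
principle for $\bDelta^0_2$-functions and the determinacy $\ADL$ of all
Lipschitz games are equivalent, assuming $\DCR$ and a regularity hypothesis
(the Baire property for all sets, or $\NFS$). The case of $\SLO^\Bor$ is left
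open in \cite{am,a07}. Motto Ros \cite{mrgames} treated higher Borel levels
using the determinacy of suitable reduction games, again with the Baire
property. Concerning the second, R.~Solovay conjectured that $\SLOW$ implies
$\AD$ in $L(\RR)$ (see \cite{a07}). Wadge's Lemma was known to imply
determinacy at the first projective level by L.~Harrington \cite{harrington},
and at the second by G.~Hjorth \cite{hjorth}. Two other weakenings of $\AD$
are known to imply it in $L(\RR)$ by arguments related to ours: determinacy
with strategies from an arbitrary family of functions indexed by the reals
(A.~S.~Kechris \cite{kcompl}), and Blackwell determinacy (Martin, I.~Neeman and
M.~Vervoort \cite{mnv}).

In this paper we prove the following, working in $\ZF+\ACOR$.
\begin{enumerate}[A)]
\item If $\SLO^\F$ holds for some $\F$ which is a surjective image of $\RR$,
then every Suslin set is determined (Theorem \ref{theorsuslin}). By a theorem of
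Kechris and W.~H.~Woodin, $\SLO^\F+\DCR$ therefore implies that $\AD$ holds in
$L(\RR)$. This proves Solovay's conjecture over $\ZF+\DCR$, for all sets of
reductions at once.
\item Under $\DCR$, Wadge's Lemma for projective sets is equivalent to
Projective Determinacy, even if Borel reductions are allowed (Corollary
\ref{corPD}).
\item $\SLO^\Bor$, $\SLOW$, $\SLOL$ and $\ADL$ are equivalent, and they imply
$\NFS$ (Theorems \ref{theorlipschitz} and \ref{theorflip}).
\item Question \ref{q1} has a positive answer. Thus the hypothesis $\SLOL+\NFS$
in the main theorem of \cite{mr} can be replaced by the necessary and sufficient
condition $\SLO^\F$ (Theorem \ref{theorstructure}).
\end{enumerate}
We do not prove that $\SLOW$ implies $\AD$ without assuming $V=L(\RR)$.

The common tool is the notion of \emph{chain}, introduced in Section
\ref{sectionchains}. A reduction between two sets controls just one bit of
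information about each real. By letting a real carry an index for a reduction,
and following the resulting orbit, we make this bit control comparisons between
ordinals. Section \ref{sectionsuslin} turns such comparisons into winning
strategies. Sections \ref{sectionlipschitz} and \ref{sectionflip} deal with
Lipschitz games and flip-sets, and Section \ref{sectionstructure} returns to the
degrees.

\section{Preliminaries}

We work in $\ZF+\ACOR$, where $\ACOR$ is countable choice for sets of reals.
Any further axiom, such as dependent choice over the reals $\DCR$, is displayed
in the statement which uses it. Undefined notions can be found in
\cite{kechris,mosch}.

\subsection{Notation}

We put $\neg A=\RR\setminus A$, write $\bN_s$ for the basic open set determined
by the finite sequence $s$, and $\vec n$ for the real with constant value $n$.
The real obtained by interleaving $x$ and $y$ is $x\oplus y$, and
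$z=(z)_0\oplus(z)_1$. Through fixed recursive enumerations, a real will also be
regarded as a function from $\seqo$ (or a similar countable set) to $\omega$.

In the game $G(A)$, players $\pI$ and $\pII$ alternately play natural numbers
$x(0),x(1),\dotsc$, with $\pI$ moving first, and $\pI$ wins if $x\in A$. The
set $A$ is \emph{determined} if one of them has a winning strategy. In the
\emph{Lipschitz game} $G_\LL(A,B)$ the players produce in the same way the
sequence $a(0),b(0),a(1),b(1),\dotsc$, and $\pII$ wins the run $(a,b)$ if
$a\in A\iff b\in B$. The axiom $\ADL$ says that all Lipschitz games are
determined. Wadge's argument shows that $\ADL\imp\SLOL$.

A \emph{flip-set} is a set $Z\subseteq\Can$ which contains exactly one of any
two sequences differing in exactly one coordinate.

\subsection{Reducibilities}\label{subsecred}

A \emph{parametrization} of $\F\subseteq{}^\RR\RR$ is a function
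$e\colon\RR\times\RR\to\RR$ such that each $f\in\F$ equals $e_p=e(p,\cdot)$ for
some $p\in\RR$. We call $\F$ \emph{small} if it has a parametrization. Every
surjective image of $\RR$ is small. We need two examples.

The set $\LL$ is parametrized by the total recursive function
$e(p,x)(n)=p(\restr{x}{(n+1)})$.

The set $\Bor$ has a parametrization with $\bSigma^1_2$ graph. To see this, fix a
universal analytic set $U\subseteq\RR\times\RR$ and regard $p$ as a double
sequence of reals $p_{n,k}$. Let $e(p,x)(n)$ be the least $k$ such that
$(p_{n,k},x)\in U$, or $0$ if there is none.

Following \cite{mr}, a \emph{set of reductions} is a small $\F\supseteq\LL$
which is closed under composition. Its \emph{degrees} are the classes of the
equivalence relation induced by $\leq_\F$, and the degree of $A$ is
\emph{selfdual} if $A\leq_\F\neg A$. A set of reductions $\F\subseteq\Bor$ is
\emph{Borel-amenable} if it contains all Lipschitz functions and contains
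$\bigcup_n(\restr{f_n}{D_n})$ whenever $f_n\in\F$ and $\seq{D_n}{n\in\omega}$ is
a partition of $\RR$ into sets $D_n\leq_\F\bN_{\langle0\rangle}$.

We say that the $\F$-hierarchy \emph{looks like the Wadge one} if:
\begin{enumerate}[i)]
\item $\SLO^\F$ holds, and the degrees are well-founded of length $\Theta$, the
supremum of the ordinals which are surjective images of $\RR$;
\item the least level is the nonselfdual pair $\{\emptyset\},\{\RR\}$, and
nonselfdual pairs alternate with single selfdual degrees;
\item a limit level is a selfdual degree if its cofinality is countable, and a
nonselfdual pair otherwise.
\end{enumerate}
Theorems 3.1, 4.6 and 5.3 of \cite{mr} give the following.

\begin{theorem}[Motto Ros; $\SLOL+\NFS+\DCR$]\label{theorMR}
If $\F$ is Borel-amenable, then the $\F$-hierarchy looks like the Wadge one.
\end{theorem}

\subsection{Suslin sets}

A set $A\subseteq\RR$ is \emph{Suslin} if it is the projection of the set of
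branches of a tree on $\omega\times\lambda$, for some ordinal $\lambda$. By
Shoenfield's theorem every $\bSigma^1_2$ set is Suslin.

A \emph{semiscale} on $A$ is a sequence $\seq{\fhi_n}{n\in\omega}$ of
ordinal-valued functions on $A$ with the following property: if $z_i\in A$,
$z_i\to x$, and $\seq{\fhi_n(z_i)}{i\in\omega}$ is eventually constant for each
$n$, then $x\in A$. Every Suslin set has a semiscale: let $\fhi_n(z)$ be the
$n$-th term of the leftmost branch witnessing $z\in A$. A semiscale is
\emph{projective} if the set
$\{(n,z,z')\mid z,z'\in A\wedge\fhi_n(z)\leq\fhi_n(z')\}$ is projective.

We use two more published results. The first follows from the scale property
of $\bSigma^1_2$ and the Second Periodicity Theorem \cite[4E and 6C]{mosch}.
The second is from \cite{kw}.

\begin{theorem}[Moschovakis; $\DCR$]\label{theorperiodicity}
Every $\bSigma^1_2$ set has a projective semiscale. If $n\geq1$ and all
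$\bDelta^1_{2n}$ sets are determined, then every $\bSigma^1_{2n+2}$ set has a
projective semiscale.
\end{theorem}

\begin{theorem}[Kechris--Woodin; $\DC+V=L(\RR)$]\label{theorKW}
If every Suslin set is determined, then $\AD$ holds.
\end{theorem}

\section{Chains}\label{sectionchains}

Fix a small set $\F$ with a parametrization $e$, and put
\[ T(x)=e((x)_0,x),\qquad \tau_p(y)=(T(p\oplus y))_1 . \]
Thus $T$ applies to $x$ the function for which $x$ carries an index, as in the
definition of Solovay's jump operator (see \cite{a07}). The maps $\tau_p$ need
not belong to $\F$.

\begin{defin}
Let $\succ_0$ and $\succ_1$ be arbitrary binary relations on $\RR$. A
\emph{chain} is an infinite sequence of reals such that
\[ y_0\succ_0 y_1\succ_1 y_2\succ_0 y_3\succ_1\dotsb . \]
The pair $(\succ_0,\succ_1)$ is \emph{colourable} if there is a function $c$
from the set of chains to $\{0,1\}$ such that
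$c(y_0,y_1,\dotsc)\neq c(y_2,y_3,\dotsc)$ for every chain.
\end{defin}

In particular, a pair without chains is colourable.

\begin{lemma}[$\SLO^\F$]\label{lemmachain}
If $(\succ_0,\succ_1)$ is colourable, then there are $i\in\{0,1\}$ and $p\in\RR$
such that $y\succ_i\tau_p(y)$ holds for no $y\in\RR$.
\end{lemma}

\begin{proof}
For $x\in\RR$ put $y_n(x)=(T^n(x))_1$. We will define
$a_0,a_1\colon\RR\to\{0,1\}$ such that for every $x$
\begin{align}
y_0(x)\succ_0y_1(x)\ &\imp\ a_0(x)=1-a_1(T(x)),\label{eqa0}\\
y_0(x)\succ_1y_1(x)\ &\imp\ a_1(x)=a_0(T(x)).\label{eqa1}
\end{align}
Read the subscripts of $\succ$ modulo $2$. Let $\ell_i(x)$ be the least $n$ such
that $y_n(x)\succ_{i+n}y_{n+1}(x)$ fails, and let $\ell_i(x)=\omega$ if there is
no such $n$.

When $\ell_i(x)$ is finite we define $a_i(x)$ by recursion on this number. If it
is $0$, put $a_i(x)=0$. Otherwise $\ell_{1-i}(T(x))=\ell_i(x)-1$, and we take
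the equation in \eqref{eqa0} or \eqref{eqa1} as the definition. In the
remaining cases put
\begin{align*}
a_0(x)&=c(y_0(x),y_1(x),\dotsc)\quad\text{if }\ell_0(x)=\omega,\\
a_1(x)&=c(y_1(x),y_2(x),\dotsc)\quad\text{if }\ell_1(x)=\omega,
\end{align*}
where $c$ witnesses colourability. If $\ell_0(x)=\omega$, then
$\ell_1(T(x))=\omega$ and $a_1(T(x))=c(y_2(x),y_3(x),\dotsc)=1-a_0(x)$. If
$\ell_1(x)=\omega$, then $\ell_0(T(x))=\omega$ and $a_0(T(x))=a_1(x)$. So
\eqref{eqa0} and \eqref{eqa1} always hold.

Now apply $\SLO^\F$ to the sets $A_i=\{x\mid a_i(x)=1\}$. Notice that for
$x=p\oplus y$ we have $T(x)=e_p(x)$, $y_0(x)=y$ and $y_1(x)=\tau_p(y)$. If $e_p$
reduces $A_0$ to $A_1$, then $a_0(x)=a_1(T(x))$ for all such $x$, so
$y\succ_0\tau_p(y)$ is excluded by \eqref{eqa0}. If $e_p$ reduces $\neg A_1$ to
$A_0$, then $a_1(x)\neq a_0(T(x))$ for all such $x$, so $y\succ_1\tau_p(y)$ is
excluded by \eqref{eqa1}.
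\end{proof}

\begin{remark}\label{remlocal}
The principle $\SLO^\F$ has been applied only to $A_0$ and $A_1$. If there are
no chains, then $a_i(x)$ depends only on $i$ and the natural number
$\ell_i(x)$. If moreover $e$, $\succ_0$ and $\succ_1$ are projective, then so is
$\{(n,x)\mid\ell_i(x)=n\}$, and hence so are $A_0$ and $A_1$.
\end{remark}

\section{The determinacy of Suslin sets}\label{sectionsuslin}

We keep $\F$, $e$ and the maps $\tau_p$ from the previous Section. Each real
will describe a system of options for player $\pII$, and ordinal ranks will
measure how quickly $\pI$ can exhaust them. Lemma \ref{lemmachain} will provide,
at each position, a move of $\pI$ which is quickest against all sufficiently
rich systems whose runs are won by $\pII$.

The argument borrows from several classical proofs. Choosing a best move by
comparing ordinals comes from Moschovakis' Third Periodicity Theorem
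\cite[6E]{mosch}. Closing off under the opponent's strategy in $\omega$ steps
comes from the proofs by Solovay and Martin of measurability and partition
properties under $\AD$. The general plan is that of the derivation of Suslin
determinacy from partition properties in \cite{kkmw}.

Using a fixed recursive homeomorphism, regard each real $y$ as a sequence
\[ y=\seq{(\mathbf p_n,o_n)}{n\in\omega},\qquad
\mathbf p_n\in{}^\omega\RR,\quad o_n\in(\omega\times\omega)\cup\{*\}. \]
Let $y^+$ be the real obtained by deleting the first term of this sequence, and
put $r_j(y)=\tau_{\mathbf p_0(j)}(y)$ for $j\in\omega$. By recursion on $k$,
for all $y$ simultaneously, define subsets of $\omega\times\omega\times\RR$ by
\begin{align*}
E_0(y)&=\begin{cases}\{(m,m',y^+)\}&\text{if }o_0=(m,m'),\\
\emptyset&\text{if }o_0=*,\end{cases}\\
E_{k+1}(y)&=E_k(y)\cup\bigcup\nolimits_{j\in\omega}E_k(r_j(y)),
\end{align*}
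and let $E(y)=\bigcup_kE_k(y)$. An element $(m,m',y')$ of $E(y)$ is an
\emph{option}: if $\pI$ plays $m$, then $\pII$ may reply $m'$ and continue with
the options of $y'$. By construction
\begin{equation}\label{eqincl}
E(r_j(y))\subseteq E(y)\qquad\text{for all }j\text{ and }y.
\end{equation}
Moreover $E(y)$ is the union of the sets
$E_0(r_{j_1}\circ\dotsb\circ r_{j_l}(y))$ for
$\langle j_1,\dotsc,j_l\rangle\in\seqo$. Hence it is countable and has a
canonical enumeration.

Let $s\in\seqo$ have length $2n$. Define $K_{s,k}(y)$ to be the set of those
$z\in\bN_s$ for which there are reals $v_n,v_{n+1},\dotsc$ such that $v_n=y$,
\[ (z(2l),z(2l+1),v_{l+1})\in E(v_l)\qquad\text{for all }l\geq n, \]
and the first of these options belongs to $E_k(y)$. Then
$K_s(y)=\bigcup_kK_{s,k}(y)$ is the set of runs which $\pII$ can produce from
the position $s$, starting with the options of $y$.

Finally, define by transfinite recursion
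\[ W_\alpha=\Bigl\{y\Bigm|\exists m\,\forall m'\,\forall y'\,
\bigl((m,m',y')\in E(y)\imp y'\in\bigcup\nolimits_{\beta<\alpha}W_\beta\bigr)\Bigr\}. \]
Let $\rho(y)$ be the least $\alpha$ such that $y\in W_\alpha$, or $\infty$ if
there is none. Here $\infty$ is above all ordinals, and $\infty+1=\infty$. Put
\[ \rho_m(y)=\sup\{\rho(y')+1\mid\exists m'\,((m,m',y')\in E(y))\},\]
with $\sup\emptyset=0$. Since $y\in W_\alpha$ if and only if
$\rho_m(y)\leq\alpha$ for some $m$, we have $\rho(y)=\min_m\rho_m(y)$. Let
$\chi_m(y)=1$ if $\rho_m(y)=\rho(y)$, and $\chi_m(y)=0$ otherwise.

\begin{lemma}\label{lemmarank}
\begin{enumerate}[i)]
\item For every $y$ there is $m$ such that $\chi_m(y)=1$.
\item If $E(y_0)\supseteq E(y_1)\supseteq\dotsb$, then
$\seq{\chi_m(y_n)}{n\in\omega}$ is eventually constant for each $m$.
\item If $\rho(y)=\infty$, then $\pII$ has a strategy all of whose runs belong
to $K_\emptyset(y)$.
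\end{enumerate}
\end{lemma}

\begin{proof}
Part \textit{i)} holds because $\rho(y)=\min_m\rho_m(y)$. In part \textit{ii)},
the sequence $\seq{\rho_m(y_n)}{n\in\omega}$ is non-increasing for each $m$,
hence so is $\seq{\rho(y_n)}{n\in\omega}$. Each of these sequences is therefore
eventually constant.

For part \textit{iii)}, if $\rho(v)=\infty$ then $\rho_m(v)=\infty$ for every
$m$. So for every $m$ there is $(m,m',v')\in E(v)$ with $\rho(v')=\infty$.
Starting with $v=y$, player $\pII$ answers each move $m$ by taking the first
such option in the canonical enumeration of $E(v)$, playing $m'$, and replacing
$v$ with $v'$.
\end{proof}

\begin{theorem}\label{theorsuslin}
If $\SLO^\F$ holds for some small $\F$, then every set with a semiscale is
determined. In particular, every Suslin set is determined.
\end{theorem}

\begin{proof}
Let $\seq{\fhi_n}{n\in\omega}$ be a semiscale on $A$, and suppose that $\pII$
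has no winning strategy in $G(A)$. We construct one for $\pI$.

For $z\in A$ put $\bar\fhi_n(z)=\langle\fhi_0(z),\dotsc,\fhi_{n-1}(z)\rangle$.
For $s\in\seqo$ of length $2n$ and $y\in\RR$ put
\[ \delta_s(y)=\min\{\bar\fhi_n(z)\conc k\mid k\in\omega\wedge
z\in A\cap K_{s,k}(y)\}, \]
where sequences of ordinals of length $n+1$ are well-ordered lexicographically.
If $A\cap K_s(y)=\emptyset$, let $\delta_s(y)=\infty$, which is taken to be above
all these sequences.

Fix $s$ and $m\in\omega$. For $i\in\{0,1\}$, let $y\succ_iy'$ mean that
\[ \delta_s(y')<\delta_s(y)\quad\vee\quad
\bigl(\delta_s(y')=\delta_s(y)\ \wedge\ E(y')\subseteq E(y)\ \wedge\
\chi_m(y)=i\bigr). \]
This pair has no chains. Indeed, along a chain $\delta_s$ would be
non-increasing, hence eventually constant. From then on the sets $E(y_n)$ would
be non-increasing while $\chi_m(y_n)$ alternates, contrary to Lemma
\ref{lemmarank}. By Lemma \ref{lemmachain} and $\ACOR$ we can thus choose, for
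all $s$ and $m$, some $i_{s,m}\in\{0,1\}$ and $p_{s,m}\in\RR$ such that for
every $y$
\begin{gather}
\delta_s(\tau_{p_{s,m}}(y))\geq\delta_s(y),\label{eqdelta}\\
\bigl(\delta_s(y)=\infty\ \wedge\ E(\tau_{p_{s,m}}(y))\subseteq E(y)\bigr)
\ \imp\ \chi_m(y)\neq i_{s,m}.\label{eqchi}
\end{gather}
Put $\mathbf q_s=\seq{p_{s,m}}{m\in\omega}$, and call $y$ \emph{$s$-adapted} if
its first term has the form $(\mathbf q_s,o)$. In this case
$r_m(y)=\tau_{p_{s,m}}(y)$ for all $m$.

\begin{claim}\label{claimdepth}
If $y$ is $s$-adapted and $\delta_s(y)\neq\infty$, then the last term of
$\delta_s(y)$ is $0$.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose that $\delta_s(y)=u\conc(k+1)$. Take $z\in A\cap K_{s,k+1}(y)$ with
$\bar\fhi_n(z)=u$, together with a sequence of options witnessing
$z\in K_{s,k+1}(y)$. By the minimality of $\delta_s(y)$, the first option is not
in $E_k(y)$. So it is in $E_k(r_j(y))$ for some $j$, and the same sequence of
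options witnesses $z\in K_{s,k}(r_j(y))$. Thus
$\delta_s(r_j(y))\leq u\conc k<\delta_s(y)$, contrary to \eqref{eqdelta}.
\end{proof}

\begin{claim}\label{claimmove}
For every $s$ there is $m$ such that $\rho_m(y)=\rho(y)$ for all $s$-adapted
$y$ with $\delta_s(y)=\infty$.
\end{claim}

\begin{proof}[Proof of the Claim]
By \eqref{eqincl} and \eqref{eqchi}, every such $y$ satisfies
$\chi_m(y)=1-i_{s,m}$ for all $m$. So it suffices to find $m$ with $i_{s,m}=0$.
Let $y^*$ have first term $(\mathbf q_s,*)$. Then $K_{s,0}(y^*)=\emptyset$, and
hence $\delta_s(y^*)=\infty$ by Claim \ref{claimdepth}. By Lemma
\ref{lemmarank} there is $m$ with $\chi_m(y^*)=1$, and then $i_{s,m}=0$.
\end{proof}

Let $\sigma(s)$ be the least $m$ given by Claim \ref{claimmove}. This defines a
strategy $\sigma$ for $\pI$. Let $x$ be a run according to $\sigma$; we must
show that $x\in A$. Put $s_n=\restr{x}{2n}$ and
\[ y_n=\seq{(\mathbf q_{s_l},(x(2l),x(2l+1)))}{l\geq n}. \]
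Then $y_n$ is $s_n$-adapted and $E_0(y_n)=\{(x(2n),x(2n+1),y_{n+1})\}$. It
follows that $K_{s_n,0}(y_n)=K_{s_{n+1}}(y_{n+1})$. Writing
$B_n=A\cap K_{s_n}(y_n)$, we get
\begin{equation}\label{eqB}
B_{n+1}=A\cap K_{s_n,0}(y_n)\subseteq B_n .
\end{equation}

Suppose that $B_0=\emptyset$. Since $\pII$ has no winning strategy, Lemma
\ref{lemmarank} gives $\rho(y_0)<\infty$. By \eqref{eqB} we have
$\delta_{s_n}(y_n)=\infty$ for all $n$. As $x(2n)=\sigma(s_n)$, it follows that
\[ \rho(y_n)=\rho_{x(2n)}(y_n)\geq\rho(y_{n+1})+1 \]
for all $n$. This is an infinite descending sequence of ordinals, a
contradiction.

Therefore $B_0\neq\emptyset$. Whenever $B_n\neq\emptyset$, let $u_n$ be the least
value of $\bar\fhi_n$ on $B_n$. Claim \ref{claimdepth} gives
$\delta_{s_n}(y_n)=u_n\conc0$, so by \eqref{eqB} the value $u_n$ is attained on
$B_{n+1}$. Hence $B_{n+1}\neq\emptyset$, and $u_n$ is also the least value of
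$\bar\fhi_n$ on $B_{n+1}$. Since the order is lexicographic, this means that
$\restr{u_{n+1}}{n}=u_n$.

By induction all the $B_n$ are nonempty. Choose $z_n\in B_n$ with
$\bar\fhi_n(z_n)=u_n$. Then $z_n\in A\cap\bN_{s_n}$, so $z_n\to x$. Moreover
$\fhi_j(z_n)=u_{j+1}(j)$ for all $n>j$. By the definition of semiscale,
$x\in A$.
\end{proof}

\begin{corollary}[$\DCR$]\label{corLR}
If $\SLO^\F$ holds for some small $\F$, then $\AD$ holds in $L(\RR)$. In
particular, if $V=L(\RR)$ then $\SLO^\F$ is equivalent to $\AD$ for every set of
reductions $\F$.
\end{corollary}

\begin{proof}
By $\DCR$, the model $L(\RR)$ satisfies $\DC$. A set which is Suslin in $L(\RR)$
is Suslin in $V$, by the absoluteness of well-foundedness. So it is determined
by Theorem \ref{theorsuslin}, and the winning strategy, being coded by a real,
belongs to $L(\RR)$. Now apply Theorem \ref{theorKW} in $L(\RR)$. The converse
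in the second statement is Wadge's Lemma.
\end{proof}

The proof also has a local form, which is meaningful in $\ZFC$.

\begin{corollary}[$\DCR$]\label{corPD}
Let $\LL\subseteq\F\subseteq\Bor$. Then every projective set is determined if
and only if ${A\leq_\F B}\vee{\neg B\leq_\F A}$ for all projective $A$ and $B$.
\end{corollary}

\begin{proof}
The forward direction is Wadge's Lemma. For the converse, by Theorem
\ref{theorperiodicity} and induction it is enough to show that every set $A$
with a projective semiscale is determined. Run the proof of Theorem
\ref{theorsuslin} with the parametrization of $\Bor$ from Subsection
\ref{subsecred}. By Remark \ref{remlocal}, we only have to check that the
relations $\succ_i$ used there are projective.

The relation ``$(m,m',y')\in E_k(y)$'' is projective in all its variables,
since it asserts the existence of a finite sequence of reals linked by the maps
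$r_j$. Hence ``$E(y')\subseteq E(y)$'' and ``$z\in K_{s,k}(y)$'' are projective.
Since the semiscale is projective, so is ``$\delta_s(y')\leq\delta_s(y)$''.

It remains to consider $\chi_m$. For each $y$ there is a sequence
$\seq{v_j}{j\in\omega}$ with $v_0=y$ whose range contains the third coordinate
of every option of every $v_j$. Given any such sequence, let
\[ R=\{(j,a,b,j')\mid(a,b,v_{j'})\in E(v_j)\}\subseteq\omega^4. \]
The sets $\{j\mid v_j\in W_\alpha\}$ are the stages of an induction on $\omega$
which is arithmetical in $R$, and which closes at a countable ordinal. Thus
``$\rho_m(v_0)=\rho(v_0)$'' is a $\bSigma^1_2$ property of $R$: it asserts the
existence of a countable well-order, and of the sequence of stages along it up
to closure, from which the equality can be read off. Quantifying over
$\seq{v_j}{j\in\omega}$, we see that $\{y\mid\chi_m(y)=1\}$ is projective.
\end{proof}

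The sets compared in this proof are more complicated than $A$. So Corollary
\ref{corPD} does not replace the exact results of \cite{harrington,hjorth} for
the first two projective levels.

\section{Borel reductions and Lipschitz games}\label{sectionlipschitz}

Theorem \ref{theorsuslin} concerns only Suslin sets. Nevertheless, it can be
used to determine Lipschitz games with arbitrary payoff: a Borel reduction
between suitable preimages of $A$ and $B$ yields a $\bSigma^1_2$ set of runs of
$G_\LL(A,B)$ which are all won by one player, and which the other cannot avoid.

\begin{theorem}\label{theorlipschitz}
$\SLO^\Bor$ implies $\ADL$. Hence $\SLO^\F$ is equivalent to $\ADL$ whenever
$\LL\subseteq\F\subseteq\Bor$.
\end{theorem}

\begin{proof}
By Theorem \ref{theorsuslin} every $\bSigma^1_2$ set is determined. Exchanging
the roles of the players by means of a dummy first move, so is every $\bPi^1_2$
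set.

Let $e$ be the parametrization of $\Bor$ from Subsection \ref{subsecred}, and
let $T$ be as in Section \ref{sectionchains}. For $x=p\oplus y$, regard $y$ as a
function from $\seqo$ to $\omega$, and define $\Phi(x),\Psi(x)\in\RR$ by
\[ \Phi(x)(n)=y\bigl(\restr{\Psi(T(x))}{n}\bigr),\qquad
\Psi(x)(n)=y\bigl(\restr{\Phi(T(x))}{(n+1)}\bigr). \]
This is a legitimate recursion: for all $x$ simultaneously, one defines
$\Phi(x)(0)$, then $\Psi(x)(0)$, then $\Phi(x)(1)$, and so on. It computes
$\Phi(x)$ and $\Psi(x)$ continuously from $\seq{T^k(x)}{k\in\omega}$, so $\Phi$
and $\Psi$ have $\bSigma^1_2$ graphs. The two equations say that
$(\Phi(x),\Psi(T(x)))$ is a run in which $\pI$ follows the strategy $y$, and
that $(\Phi(T(x)),\Psi(x))$ is a run in which $\pII$ follows the strategy $y$.

Given $A,B\subseteq\RR$, apply $\SLO^\Bor$ to $\Phi^{-1}(A)$ and $\Psi^{-1}(B)$.
Suppose first that $e_p$ reduces $\Phi^{-1}(A)$ to $\Psi^{-1}(B)$. Then
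\[ P=\{(\Phi(x),\Psi(T(x)))\mid(x)_0=p\} \]
is a $\bSigma^1_2$ set of runs of $G_\LL(A,B)$, all won by $\pII$. Every
strategy for $\pI$ has a run in $P$. By the determinacy obtained above, $\pII$
has a strategy all of whose runs are in $P$, and this strategy wins
$G_\LL(A,B)$.

Otherwise some $e_p$ reduces $\neg\Psi^{-1}(B)$ to $\Phi^{-1}(A)$. Then
\[ Q=\{(\Phi(T(x)),\Psi(x))\mid(x)_0=p\} \]
is a $\bSigma^1_2$ set of runs won by $\pI$, and every strategy for $\pII$ has a
run in $Q$. So $\pI$ has a strategy all of whose runs are in $Q$, and it wins
$G_\LL(A,B)$.

The second statement follows from $\ADL\imp\SLOL\imp\SLO^\F\imp\SLO^\Bor$.
\end{proof}

\section{The nonexistence of flip-sets}\label{sectionflip}

So far we have used Lemma \ref{lemmachain} only for pairs without chains. A
flip-set makes many more pairs colourable, and this will lead to a
contradiction. The next proof is a marker argument of the kind used for tail
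equivalence in \cite{djk}.

\begin{lemma}\label{lemmaflip}
If there is a flip-set, then there is a function $c$ from the injective
$\omega$-sequences of reals to $\{0,1\}$ such that
$c(a_0,a_1,\dotsc)\neq c(a_1,a_2,\dotsc)$ for every such sequence.
\end{lemma}

\begin{proof}
Let $Z$ be a flip-set. Using a fixed injection of $\RR$ into $\Can$, we may
assume that $a_n\in\Can$. The accumulation points of $\{a_n\mid n\in\omega\}$
form a nonempty compact set; let $b$ be its lexicographically least element.
For $k\in\omega$ let $n_k$ be the least $n$ such that $a_n\neq b$ and
$\restr{a_n}{k}=\restr{b}{k}$, and put $n_{-1}=0$. Define $w\in\Can$ by
$w(k)\equiv n_k-n_{k-1}\pmod 2$, and let $c(a_0,a_1,\dotsc)=1$ if and only if
$w\in Z$.

Let $b'$, $n'_k$ and $w'$ be obtained in the same way from
$\langle a_1,a_2,\dotsc\rangle$. Then $b'=b$. For all large $k$ we have
$n_k\neq0$, and hence $n'_k=n_k-1$. So $w$ and $w'$ differ in finitely many
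coordinates. The number of these is odd, because for large $K$
\[ \sum\nolimits_{k\leq K}(w(k)+w'(k))\equiv n_K+n'_K\equiv1\pmod 2. \]
Thus exactly one of $w$ and $w'$ belongs to $Z$.
\end{proof}

The following proof adapts Martin's argument that, under $\AD$, a set which is
cofinal in the Turing degrees contains a pointed perfect set. That this
conclusion yields the Baire property is due to Y.~Peng, L.~Wu and L.~Yu
\cite{pwy}.

\begin{theorem}\label{theorflip}
$\SLOL$ implies $\NFS$.
\end{theorem}

\begin{proof}
Assume $\SLOL$, and suppose that $Z$ is a flip-set. Changing the first coordinate
is a homeomorphism of $\Can$ which exchanges $Z$ with its complement, so $Z$ is
not meager.

Write $y'\sqsubseteq y$ if $y'=g(y)$ for some \emph{total} recursive
$g\colon\RR\to\RR$. This is a preorder. We use the recursive parametrization of
$\LL$, so that $(p,y)\mapsto\tau_p(y)$ is total recursive and
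\begin{equation}\label{eqcone}
p\sqsubseteq y\ \imp\ \tau_p(y)\sqsubseteq y .
\end{equation}

Let $\seq{t_l}{l\in\omega}$ enumerate ${}^{<\omega}2$. Regarding $z\in\RR$ as a
function on $\omega\times{}^{<\omega}2$, define subsets of $\Can$ by
\[ D_k(z)=\bigcup\{\bN_{s\conc t_{z(k,s)}}\mid s\in{}^{<\omega}2\},\qquad
C(z)=\bigcap\nolimits_kD_k(z). \]
Each $D_k(z)$ is dense and open, and each comeager set contains some $C(z)$.
Moreover, for fixed $x$ and $k$ the set $\{z\mid x\in D_k(z)\}$ is open.

For $y\in\RR$, let $\xi(y)$ be the binary sequence obtained from $(y)_1$ by
deleting all terms greater than $1$. Put
\[ Y=\{y\mid\xi(y)\text{ is infinite}\ \wedge\ \xi(y)\in Z\ \wedge\
\forall z\sqsubseteq y\,(\xi(y)\in C(z))\}. \]

\begin{claim}\label{claimcofinal}
For every $p\in\RR$ there is $y\in Y$ such that $p\sqsubseteq y$.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $\seq{(g_n,k_n)}{n\in\omega}$ list all pairs consisting of a total recursive
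function from $\RR$ to $\RR$ and a natural number. Since $Z$ is not meager,
there is $x\in Z$ such that
\[ x\in D_{k_n}\bigl(g_n(p\oplus(v\conc\vec2))\bigr)\qquad
\text{for all }n\in\omega\text{ and }v\in\seqo . \]
Put $v_0=\emptyset$. Given $v_n$, by the continuity of $g_n$ there is a finite
initial segment $v'_n\supseteq v_n$ of $v_n\conc\vec2$ such that
$x\in D_{k_n}(g_n(p\oplus w))$ for all $w\in\bN_{v'_n}$. Take the shortest one
and put $v_{n+1}=v'_n\conc x(n)$. Let $y=p\oplus\bigcup_nv_n$. Then
$p\sqsubseteq y$, $\xi(y)=x$, and $x\in D_{k_n}(g_n(y))$ for all $n$. Hence
$y\in Y$.
\end{proof}

Now define
\begin{align*}
y\succ_0y'&\iff y'\sqsubseteq y\ \wedge\ y\in Y,\\
y\succ_1y'&\iff y'\sqsubseteq y\ \wedge\ (y'\notin Y\ \vee\ y\not\sqsubseteq y').
\end{align*}
In a chain $\seq{y_n}{n\in\omega}$ we have $y_{n+1}\sqsubseteq y_n$ and
$y_{2n}\in Y$ for all $n$, and therefore $y_{2n+1}\not\sqsubseteq y_{2n+2}$. So
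the reals $y_{2n}$ are pairwise distinct: if $y_{2n}=y_{2l}$ with $n<l$, then
$y_{2n+1}\sqsubseteq y_{2l}\sqsubseteq y_{2n+2}$. Applying the function from
Lemma \ref{lemmaflip} to $\seq{y_{2n}}{n\in\omega}$, we see that
$(\succ_0,\succ_1)$ is colourable. Let $i$ and $p$ be given by Lemma
\ref{lemmachain}.

By Claim \ref{claimcofinal} and \eqref{eqcone} there is $y$ with
$y\succ_0\tau_p(y)$, so $i=1$. Using \eqref{eqcone} again, we get that
$\tau_p(y)\in Y$ and $y\sqsubseteq\tau_p(y)$ whenever $p\sqsubseteq y$. In
particular, for every $z\in\RR$ the real $\tau_p(p\oplus z)$ belongs to $Y$ and
is $\sqsubseteq$-above $z$. Hence
\[ H=\{\xi(\tau_p(p\oplus z))\mid z\in\RR\} \]
is an analytic subset of $Z$ which meets every $C(z)$. Thus $H$ is nonmeager and
has the Baire property, so $Z$ is comeager in some $\bN_s$. But changing the
coordinate $\leng(s)$ is a homeomorphism of $\bN_s$ which exchanges
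$\bN_s\cap Z$ with $\bN_s\setminus Z$. These two disjoint sets are then both
comeager in $\bN_s$, a contradiction.
\end{proof}

\section{The structure of the degrees}\label{sectionstructure}

We can now answer Question \ref{q1}.

\begin{theorem}[$\DCR$]\label{theorstructure}
For a Borel-amenable set of reductions $\F$, the following are equivalent:
\begin{enumerate}[i)]
\item $\SLO^\F$;
\item $\ADL$;
\item $\SLOL+\NFS$;
\item the hierarchy induced by every Borel-amenable set of reductions looks like
the Wadge one;
\item the $\F$-hierarchy looks like the Wadge one.
\end{enumerate}
Each of these statements implies that $\AD$ holds in $L(\RR)$, and is equivalent
to $\AD$ if $V=L(\RR)$.
\end{theorem}

\begin{proof}
Theorem \ref{theorlipschitz} gives \textit{i)} $\imp$ \textit{ii)}. Wadge's
argument and Theorem \ref{theorflip} give \textit{ii)} $\imp$ \textit{iii)}, and
Theorem \ref{theorMR} gives \textit{iii)} $\imp$ \textit{iv)}. The implications
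\textit{iv)} $\imp$ \textit{v)} $\imp$ \textit{i)} are immediate. The last
sentence follows from Corollary \ref{corLR}.
\end{proof}

Our answer to Question \ref{q2} is complete under $\DCR+V=L(\RR)$, and also, by
Theorem \ref{theorsuslin}, when every set of reals is Suslin. In general it is
not. The proof of Theorem \ref{theorsuslin} produces members of $A$ converging
to a given run, and the semiscale is our only means of concluding that the limit
is in $A$. The following therefore remains open.

\begin{question}
Does $\ZF+\DCR+\SLOW$ prove $\AD$? Does it at least prove that every set of
reals has the Baire property?
\end{question}

\end{document}
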